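\documentclass[11pt,a4paper,reqno]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{definition}{Definition}
\newtheorem*{note}{Note}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]

\newcommand{\LS}{\ensuremath{\mathsf{LS}}}
\newcommand{\LSinf}{\ensuremath{\mathsf{LS}^{\infty}_{+,*}}}
\newcommand{\ExtLS}{\ensuremath{\mathsf{Ext}\textrm{-}\mathsf{LS}_{+,*}}}
\newcommand{\ebvp}{\ensuremath{\mathsf{eBVP}}}
\newcommand{\IP}{\ensuremath{\mathsf{IPHP}_K}}
\newcommand{\IPor}{\ensuremath{\mathsf{IPHP}^{\vee}_K}}
\newcommand{\IPsum}{\ensuremath{\mathsf{IPHP}^{+}_K}}
\DeclareMathOperator{\core}{core}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\load}{load}

\title{Lower bounds for semialgebraic proofs of arbitrary degree}
\author{Claude}
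\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The system {\ExtLS} of Alekseev and Hirsch \cite{AH22} derives polynomial
inequalities using sums, products, squares and extension variables.
We prove that without the extension rule it is not polynomially bounded:
explicit formulas in CNF of size $N$ require refutations of size
$N^{\Omega(\sqrt{\log N})}$. The refutations are dag-like, and there is no
restriction on their degree or coefficients.
For an explicit system of linear inequalities we also allow a large part of the
extension rule. The same bound holds when extension variables compute Boolean
circuits of depth up to $c\sqrt{\log N}$, for a constant $c>0$. It stays
superpolynomial when arbitrary algebraic extension variables are used on top of
these up to degree $o(\log N)$. The bounds are unconditional and survive the
addition of any sound rules with boundedly many premises.
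On the other hand, both instances have polynomial-size refutations of degree
$O(\log N)$ once new variables may denote linear forms.
\end{abstract}

\tableofcontents

\section{Introduction}
A dynamic semialgebraic proof derives polynomial inequalities one after another
and may use each of them many times. The basic example is the Lov\'asz--Schrijver
system {\LS}, whose lines have degree two \cite{Pud99}. Slightly higher degree
already gives short refutations of Tseitin formulas and of the clique--coloring
formulas \cite{GHP02}. The second fact rules out monotone interpolation, the usual
route to dag-like lower bounds for inequalities. At the top of this family is
{\LSinf}, which has squares, products of inequalities and no bound on the degree.
Adding Tseitin's extension rule gives the system {\ExtLS} of Alekseev and Hirsch
\cite{AH22}.

For polynomial \emph{equations}, instances that do not come from Boolean formulas
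have led to lower bounds even in the presence of the extension rule
\cite{AGHT20,Ale21}. Alekseev and Hirsch asked whether such instances could give
superpolynomial lower bounds for polynomial \emph{inequalities}, if only for {\LS}.
A recent preprint of Sheshadri \cite{She26} announces an exponential bound for
dag-like {\LS} with squares, a system of degree two. For higher degree, the bounds
we know of concern static or tree-like reasoning with inequalities
\cite{GHP02,BPS07,GP18}. The closest to our work is the theorem of de~Rezende,
Engstr\"om, Ghannane and Risse \cite{dREGR26}. They show that random clique
formulas are superpolynomially hard for \emph{tree-like} semantic proofs whose
lines have descriptions \emph{shorter than the formula}. A proof in {\LSinf} need
not have either property.

\emph{Our results.} We answer three questions.
\begin{enumerate}
\item Is {\LSinf} polynomially bounded? It is not. Explicit formulas in CNF of
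size $N$ require $N^{\Omega(\sqrt{\log N})}$ lines or monomials
(Theorem~\ref{th:cnf}). The bound holds for arbitrary real coefficients and for
semantic inference. So it persists if one adds cutting planes of any degree, the
square root rule, or the {\ebvp} rule of \cite{AH22}.
\item Do instances that are not in CNF give bounds in the presence of extension
variables? They do. For an explicit system of linear inequalities in Boolean
variables, the same bound holds when the polynomials may use all gates of a
Boolean circuit of depth $c\sqrt{\log N}$ (Theorem~\ref{th:ext}). This covers
dag-like Frege proofs whose lines are thresholds of bounded-depth circuits. It
also gives a superpolynomial bound for those {\ExtLS} refutations in which the
remaining extension variables contribute degree $o(\log N)$
(Corollary~\ref{cor:extls}).
\item Which extension variables make these instances easy? Linear forms suffice,
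with degree $O(\log N)$ (Theorem~\ref{th:upper}). Thus the extension rule cannot
be eliminated from {\ExtLS} at polynomial cost, and the degree bound $o(\log N)$
is the best possible for our instances.
\end{enumerate}
Our bounds are not exponential, and our formulas in CNF have wide clauses. We do
not prove a lower bound for the full system {\ExtLS}.

\emph{Our methods.}
The hard instances encode the pigeonhole principle composed with the indexing
gadget, as in lifting theorems \cite{RM99,GGKS20}. Each pigeon has a short pointer
into a large table, and the table tells it its hole. We spread every pointer bit
over many variables. A random restriction then makes all lines have low degree in
the pointer bits, as in the circuit lower bounds of \cite{RW93,Vio07}. After that
a line is still long, but once the table is fixed it is one of few functions of
the pointers. Counting the possible lines is the idea behind \cite{dREGR26}.

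The main step (Theorem~\ref{th:dag}) is a lower bound for dag-like protocols, in
the sense of \cite{Raz95,Sok17}, about whose nodes nothing else is assumed. In
particular the nodes need not be close to rectangles, as they are in
\cite{GGKS20}. We keep for every table a list of the nodes that can still matter,
and we shrink all the lists by a polynomial factor many times in a row. The known
tools we use are the density-restoring partition \cite{GLMWZ16,GPW20}, the
entropy potential of correlation rounding \cite{BRS11,RT12}, and the sunflower
lemma \cite{ER60}.

\emph{The organization of the paper.} The preparatory sections are these.
\begin{description}
\item[Section~\ref{sec:prelim}.] The proof systems and the hard instances.
\item[Section~\ref{sec:basic}.] Four lemmas about pointers and tables.
\item[Section~\ref{sec:dag}.] The lower bound for dags.
\end{description}
The three results follow.
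\begin{description}
\item[Section~\ref{sec:cnf}.] The lower bound for formulas in CNF.
\item[Section~\ref{sec:ext}.] The lower bound with extension variables.
\item[Section~\ref{sec:upper}.] The upper bound.
\end{description}
\textbf{Section~\ref{sec:oq}} lists open questions.

\section{Preliminaries}\label{sec:prelim}
Logarithms are binary, and $[n]=\{1,\dots,n\}$. Random elements of finite sets are
uniform. Throughout the paper $a$ is a sufficiently large integer, and
\[
K=2^a,\qquad \ell=100a,\qquad m=2^\ell=K^{100}.
\]

\subsection{Semialgebraic proof systems}
All input variables are Boolean. A negated variable $\neg z$ is written as $1-z$,
and a clause $\lambda_1\vee\dots\vee\lambda_n$ as
$\lambda_1+\dots+\lambda_n-1\ge0$.

\begin{definition}[{\ExtLS}, \cite{AH22}]
An {\ExtLS} refutation of a system of inequalities is a sequence of inequalities
$f\ge0$ in which the last $f$ is a negative constant and every $f$ is
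\begin{itemize}
\item a polynomial of the system, or one of $z$, $1-z$, $\pm(z^2-z)$ for an input
variable $z$, or the square of any variable; or
\item the sum or the product of two earlier polynomials; or
\item one of the two polynomials $\pm(v-g)$ introducing a fresh variable $v$, where
$g$ is a sum, a product or a copy of earlier variables and constants.
\end{itemize}
\end{definition}

\begin{definition}[{\LSinf}, cf.\ \cite{GHP02}]
The system {\LSinf} is obtained by removing the last rule, admitting $g^2\ge0$ for
every polynomial $g$, and admitting multiplication by positive rationals.
\end{definition}

Polynomials are written as sums of monomials, and the size of a refutation is its
bit length. The lower bounds use only that the size is at least the number of
lines and at least the number of distinct monomials.

\subsection{Semantic refutations}
Our instances are indexed by $K$, and we prove the bounds in the following model.

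\begin{definition}[semantic refutation]
A \emph{line} is an arbitrary Boolean combination of at most $\sqrt K$ polynomial
inequalities with real coefficients. A \emph{semantic refutation} is a sequence of
lines ending with an identically false one. Every line is an input inequality, or
is implied on Boolean assignments by at most $\sqrt K$ earlier lines.
\end{definition}

\begin{definition}[degree over a circuit]
A \emph{Boolean circuit} $\Gamma$ has AND and OR gates of unbounded fan-in, applied
to input variables, earlier gates and their negations. Its depth is the largest
number of gates on a path. A semantic refutation has \emph{degree $d$ over
$\Gamma$} if each of its polynomials, as a function on Boolean assignments, is a
polynomial of degree at most $d$ in the input variables and the values of the
gates of $\Gamma$.
\end{definition}

\begin{note}
Every {\LSinf} refutation is semantic, and it remains so if we add
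Chv\'atal--Gomory rounding or the square root rule. The {\ebvp} rule of
\cite{AH22} is sound but has many premises $f_i^2-f_i=0$. They can be merged, one
at a time, into the line $\sum_i(f_i^2-f_i)^2=0$. This increases the size
polynomially and at most doubles the degree.
\end{note}

\subsection{The hard instances}
A \emph{cell} is a pair $e=(j,\alpha)$, where $j$ is a pigeon and
$\alpha\in\{0,1\}^\ell$.

\begin{definition}[indexed pigeonhole principle]
The formula {\IP} has pointer variables $p_{j,i}$ for $j\in[K+1]$, $i\in[\ell]$,
and table variables $t_{e,h}$ for cells $e$ and holes $h\in[K]$. It has the clause
$\bigvee_h t_{e,h}$ for every cell $e$. For all cells $e=(j,\alpha)$,
$e'=(j',\alpha')$ with $j\ne j'$ and every hole $h$, it has the \emph{collision
clause}
\[
[p_j\ne\alpha]\vee[p_{j'}\ne\alpha']\vee\neg t_{e,h}\vee\neg t_{e',h}.
\]
Here $[p_j\ne\alpha]$ is the clause of $\ell$ literals that is false exactly when
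$(p_{j,1},\dots,p_{j,\ell})=\alpha$.
\end{definition}

We replace every pointer variable $p$ by its own \emph{group} of new variables, in
two ways.

\begin{definition}[{\IPor} and {\IPsum}]
In the formula {\IPor}, the group of $p$ is
$z^0_1,\dots,z^0_m,z^1_1,\dots,z^1_m$. The literal $p$ is replaced by
$\bigvee_b z^1_b$, and $\neg p$ by $\bigvee_b z^0_b$. We add the clause
$\neg z\vee\neg z'$ for every two distinct variables of a group.

In the system of linear inequalities {\IPsum}, the group of $p$ is
$z_1,\dots,z_{2m+1}$. We substitute $z_1+\dots+z_{2m+1}-m$ for $p$ in the
inequalities of {\IP} and in $0\le p\le1$.
\end{definition}

Both are unsatisfiable by the pigeonhole principle. Both have size
$N=K^{\Theta(1)}$, so that $a=\Theta(\log N)$.

\section{Pointers, tables and basic lemmas}\label{sec:basic}
In this section and the next we fix an integer $r\ge1$ and put
\[
w=64^r,\qquad q=w^4=2^{24r},\qquad \Delta=K^7 .
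\]
We assume that $q\le K$, and we work with only $q+1$ pigeons and $q$ holes.

Let $V=[q+1]\times\{0,1\}^\ell$ be the set of cells. A \emph{pointer}
$x\subseteq V$ contains exactly one cell of every pigeon. A \emph{table} is a map
$y\colon V\to[q]$. The \emph{deficiency} of a nonempty set $Y$ of tables is
$\df Y=\log(q^{|V|}/|Y|)$.

\begin{definition}[core, weight, spread set]
For a nonempty set $X$ of pointers put
\[
\core X=\bigcap_{x\in X}x,\qquad \|X\|=|X|\cdot m^{|\core X|/2-(q+1)} .
\]
The set $X$ is \emph{spread} if $\Pr_{x\in X}[\pi\subseteq x]\le m^{-|\pi|/2}$ for
every $\pi\subseteq V\setminus\core X$.
\end{definition}

Since $|X|\le m^{q+1-|\core X|}$, we always have
\begin{equation}\label{eq:core}
\|X\|\le K^{-50|\core X|}.
\end{equation}
The first lemma is the density-restoring partition of \cite{GLMWZ16,GPW20}.

\begin{lemma}[partition]\label{lem:part}
Let $A\subseteq X$ and $\gamma>0$. Then $A$ splits into a \emph{remainder} of size
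at most $\gamma|X|$ and spread \emph{pieces} $P$ with $\|P\|\ge\gamma\|X\|$.
\end{lemma}
\begin{proof}
Let $A'$ be the part of $A$ not yet used, and suppose $|A'|>\gamma|X|$. Take an
inclusion-maximal $\pi\subseteq V\setminus\core X$ with
$\Pr_{x\in A'}[\pi\subseteq x]\ge m^{-|\pi|/2}$; the empty set has this property.
Split off $P=\{x\in A':\pi\subseteq x\}$. By maximality, $P$ is spread and
$\core P=\core X\cup\pi$. Also $|P|\ge\gamma|X|m^{-|\pi|/2}$, which is the required
bound on $\|P\|$.
\end{proof}

\begin{lemma}[few disjoint collisions]\label{lem:petals}
Let $\rho_1,\dots,\rho_\nu\supseteq\tau$ be sets of at most $w$ cells, with the
sets $\rho_i\setminus\tau$ pairwise disjoint. Suppose that all tables of a nonempty
set $Y$ are injective on $\tau$, and that for every $i$ at least a $1/w$ fraction
of them are not injective on $\rho_i$. Then $\nu\le2w\df Y$.
\end{lemma}
\begin{proof}
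Let $Z(y)$ count the $i$ such that $y$ is not injective on $\rho_i$. Take a
uniformly random table with prescribed distinct values on $\tau$. The $\nu$ events
counted by $Z$ are independent, and each has probability at most $w^2/q=w^{-2}$.
So the expectation of $2^Z$ is at most $(1+w^{-2})^\nu\le2^{\nu/(2w)}$. By
Jensen's inequality,
\[
2^{\nu/w}\le\mathbb E_{y\in Y}\,2^{Z(y)}\le2^{\df Y}\,2^{\nu/(2w)} .\qedhere
\]
\end{proof}

\begin{definition}[good rectangle]
A rectangle $X\times Y$ is \emph{good} if $X$ is spread, $|\core X|\le w$,
$\df Y\le2\Delta$, and all tables of $Y$ are injective on $\core X$.
\end{definition}

In a good rectangle, a short message about the table does not help to point at a
collision.

\begin{lemma}[collisions are hard to find]\label{lem:find}
Let $X\times Y$ be good and $\sigma=\core X$. Let $\phi$ be a function on $Y$ with
at most $2^\Delta$ values. For every $x\in X$ and every value $b$ of $\phi$, let
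$\rho(x,b)\subseteq x$ satisfy $|\sigma\cup\rho(x,b)|\le w$. Then
\[
\Pr_{(x,y)\in X\times Y}\bigl[y\text{ is injective on }\rho(x,\phi(y))\bigr]\ge 9/10 .
\]
\end{lemma}
\begin{proof}
The fibres of $\phi$ of size less than $2^{-2\Delta}|Y|$ cover at most a
$2^{-\Delta}$ fraction of $Y$. Fix any other fibre $Y'=\phi^{-1}(b)$. Then
$\df Y'\le4\Delta$.

Call $\pi\subseteq V\setminus\sigma$ \emph{dangerous} if $|\sigma\cup\pi|\le w$ and
at least a $1/w$ fraction of $Y'$ is not injective on $\sigma\cup\pi$. Dangerous
sets are nonempty. By Lemma~\ref{lem:petals}, a maximal family of disjoint
dangerous sets has at most $8w\Delta$ members. Its union $U$ meets every dangerous
set, and $|U|\le8w^2\Delta\le K^8$.

Since $X$ is spread, $x$ meets $U$ with probability at most $K^{-42}$. If it does
not, then $\rho(x,b)\setminus\sigma$ is not dangerous. So the total probability of
failure is at most $2^{-\Delta}+K^{-42}+1/w\le1/10$.
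\end{proof}

The last lemma says that a typical table is injective on a small set of cells only
if many other tables are.

\begin{lemma}[no rare events]\label{lem:rare}
Let $X\times Y$ be good, $\sigma=\core X$, and let $g\in[K]$. There are sets
$X^-\subseteq X$ and $Y^-\subseteq Y$ with $|X^-|\le K^{-42g}|X|$ and
$|Y^-|\le K^{-2}|Y|$ that have the following property. Let $x\in X\setminus X^-$,
$\sigma\subseteq\rho\subseteq x$ and $|\rho|\le w$. If some $y\in Y\setminus Y^-$
is injective on $\rho$, then at least a $K^{-8g-4}$ fraction of $Y$ is injective
on $\rho$.
\end{lemma}
\begin{proof}
Consider the sets $\pi\subseteq V\setminus\sigma$ with $|\sigma\cup\pi|\le w$. Let
$f(\pi)$ be the fraction of $Y$ that is injective on $\sigma\cup\pi$. Call $\pi$
\emph{rare} if
\[
f(\pi)<K^{-8g-3}(1-1/w)^{|\pi|}.
\]
The empty set is not rare. Since $(1-1/w)^w\ge1/4$, every set that is not rare has
$f(\pi)\ge K^{-8g-4}$.

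We count the inclusion-minimal rare sets of size $j$. Suppose that $\nu\ge2$ of
them, $\pi_1,\dots,\pi_\nu$, form a sunflower, that is, all their pairwise
intersections equal one set $\pi_0$. By minimality $\pi_0$ is not rare. Hence the
set $Y'$ of tables in $Y$ that are injective on $\sigma\cup\pi_0$ has
$\df Y'\le2\Delta+(8g+4)a\le3\Delta$, and $f(\pi_i)<(1-1/w)f(\pi_0)$ for every
$i\ge1$. Lemma~\ref{lem:petals} applied to $Y'$ gives $\nu\le6w\Delta$.

The Erd\H os--Rado lemma \cite{ER60} says that a family of $j$-element sets with no
sunflower of more than $\nu$ members has at most $j!\,\nu^j$ members. So there are
at most $(6w^2\Delta)^j\le K^{8j}$ minimal rare sets of size $j$.

Let $Y^-$ consist of the tables that are injective on $\sigma\cup\pi$ for some
minimal rare $\pi$ with $|\pi|\le g$. Their fraction is at most
$2K^{8g}K^{-8g-3}\le K^{-2}$. Let $X^-$ consist of the pointers that contain a
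minimal rare set of size more than $g$. Their fraction is at most
$\sum_{j>g}K^{8j}K^{-50j}\le K^{-42g}$. For $x,y,\rho$ as in the statement,
$\rho\setminus\sigma$ contains no minimal rare set of either kind, so it is not
rare.
\end{proof}

\section{Small dags with few sections cannot find a collision}\label{sec:dag}
Let $X_{\rm all}$ be the set of all pointers, and let $Y_0$ contain at least half of
all tables. For $C\subseteq X_{\rm all}\times Y_0$, the \emph{sections} of $C$ are
the sets $C(y)=\{x:(x,y)\in C\}$ for $y\in Y_0$.

\begin{definition}[collision dag]
A \emph{collision dag} of size $S$ is a sequence
$C_1,\dots,C_S\subseteq X_{\rm all}\times Y_0$ such that
$C_S=X_{\rm all}\times Y_0$, every $C_u$ has at most $2^K$ distinct sections, and
every node $u\in[S]$ is of one of two kinds:
\begin{itemize}
\item a \emph{leaf}: there are cells $e\ne e'$ such that $e,e'\in x$ and
$y(e)=y(e')$ for all $(x,y)\in C_u$;
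\item an \emph{inner node}: $C_u$ is covered by the sets of at most $K$ earlier
nodes, its \emph{children}.
\end{itemize}
\end{definition}

We will show that $S>K^r$. Until then, fix a collision dag with $S\le K^r$.

\subsection{Proof strategy for the lower bound}
We keep a good rectangle inside some node. Every table $y$ has a list of earlier
nodes, and the nodes outside the list matter only for a tiny fraction of pointers.
One round goes as follows.
\begin{itemize}
\item The children of the current node cover the rectangle. So the listed nodes
cover most of it.
\item We scan the listed nodes from the earliest one, and stop when they have
covered a very small fraction $\delta$. We move to a rectangle inside one of the
scanned nodes.
\item The move reveals something about the table. Consider the earlier nodes whose
sections have not become much more likely. They still cover very little, so we
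remove them from the list.
\item By an entropy argument, the bound on the length of the list drops by a factor
of $K$.
\end{itemize}
After $r$ rounds the lists are empty, which contradicts the first item. Each round
takes the fourth root of the error. This is why we need $2^{\Theta(r)}$ pigeons.

\subsection{States}
For $0\le k\le r$ put $g_k=r\,4^{r-k}$ and $\varepsilon_k=K^{-40g_k}$. Note that
$2(r+2)g_0\le w\le K$.

\begin{definition}[state]
A \emph{state of level $k$} consists of
\begin{itemize}
\item a node $v$ and a rectangle $X\times Y\subseteq C_v$;
\item for every $y\in Y$, a \emph{list} $L(y)\subseteq[v-1]$ and an \emph{error
set} $E(y)\subseteq X$;
\item for every $u<v$, section $B$ of $C_u$ and $x\in X\cap B$, a \emph{test}
$T(u,B,x)\subseteq x$ of at most $2kg_0$ cells.
\end{itemize}
They must satisfy three conditions.
\begin{enumerate}
\item[\rm(S1)] $X$ is spread, $\|X\|\ge K^{-55(g_0-g_k)}$, $\df Y\le1+2kK^6$, and
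all tables of $Y$ are injective on $\core X$.
\item[\rm(S2)] $|L(y)|<K^{r-k}$ and $|E(y)|\le\varepsilon_k|X|$ for all $y\in Y$.
\item[\rm(S3)] If $y\in Y$, $u\in[v-1]\setminus L(y)$ and
$x\in(X\cap C_u(y))\setminus E(y)$, then $y$ is not injective on $T(u,C_u(y),x)$.
\end{enumerate}
\end{definition}

By \eqref{eq:core}, a set of weight at least $K^{-55g_0}$ has a core of at most
$2g_0$ cells. In particular, the rectangle of a state is good, and
$\df Y\le\Delta$.

\begin{lemma}[the lists cover the rectangle]\label{lem:cover}
Consider a state of level $k$ and a set $Y'\subseteq Y$ with $\df Y'\le\Delta$.
Let $T'(u,B,x)\subseteq x$ be any further tests of at most $2g_0$ cells each. Then
with probability at least $9/10-\varepsilon_k$ over $(x,y)\in X\times Y'$ there is
$u\in L(y)$ such that $x\in C_u(y)$ and $y$ is injective on $T'(u,C_u(y),x)$.
\end{lemma}
\begin{proof}
The rectangle $X\times Y'$ is good. If $v$ were a leaf with cells $e,e'$, the
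choice $\rho=\{e,e'\}$ would contradict Lemma~\ref{lem:find}. So $v$ is an inner
node.

Let $\phi(y)$ be the tuple of the sections at $y$ of the children of $v$. It takes
at most $2^{K^2}$ values. Let $u$ be the first child with $x\in C_u(y)$, and put
\[
\rho=T(u,C_u(y),x)\cup T'(u,C_u(y),x).
\]
This set depends only on $x$ and $\phi(y)$, and
$|\core X\cup\rho|\le2(k+2)g_0\le w$. By Lemma~\ref{lem:find}, $y$ is injective on
$\rho$ with probability at least $9/10$. If moreover $x\notin E(y)$, then
$u\in L(y)$ by (S3).
\end{proof}

\subsection{The shrinking lemma}
\begin{lemma}[shrinking lemma]\label{lem:shrink}
If there is a state of level $k<r$, then there is a state of level $k+1$.
\end{lemma}
\begin{proof}
Put $g=g_k$, $\varepsilon=K^{-40g}$, $\delta=K^{-20g}$ and $M=K^{r-k}$. We have
$g\ge4r$.

An \emph{item} is a pair $\omega=(u,B)$, where $u<v$ and $B$ is a section of $C_u$.
It \emph{occurs} in $y$ if $u\in L(y)$ and $C_u(y)=B$. There are at most $S2^K$
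items. We will use the bound
\begin{equation}\label{eq:count}
S\,2^K m^{q+1}+1\le2^{K^2}.
\end{equation}

\textbf{Step 1: making the lists insensitive to short messages.}
For a nonempty $Y'\subseteq Y$ define a random variable $\xi_{Y'}$ as follows.
Choose $y\in Y'$ and $i\in[M]$ independently. Output the $i$-th item occurring in
$y$, or $\bot$ if there are fewer than $i$. Its entropy $H(\xi_{Y'})$ lies between
$0$ and $K^2$. Let $Y^*$ minimize
\[
H(\xi_{Y'})+K^{-4}\log(|Y|/|Y'|).
\]
Comparison with $Y'=Y$ shows that $\df Y^*\le\df Y+K^6\le\Delta$.

Let $J$ be a function on $Y^*$ with at most $2^{K^2}$ values. Compare $Y^*$ with
each fibre of $J$ and take the average. This bounds the mutual information:
\begin{equation}\label{eq:info}
I(\xi_{Y^*};J)=H(\xi_{Y^*})-H(\xi_{Y^*}\mid J)\le K^{-4}H(J)\le K^{-2}.
\end{equation}
From now on $y$ ranges over $Y^*$. Let $\mu(\omega)$ be the probability that
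$\omega$ occurs in $y$. Then $\sum_\omega\mu(\omega)\le M$.

\textbf{Step 2: the scan.}
We construct sets $X=X_1\supseteq\dots\supseteq X_v$ and
$Y^*=Y_1\supseteq\dots\supseteq Y_v$. Suppose that $X_u$ and $Y_u$ are known and
$u<v$. For every section $B$ of $C_u$, split $X_u\cap B$ by Lemma~\ref{lem:part}
with $\gamma=\varepsilon/S\ge K^{-41g}$. Every piece $P$ satisfies
\begin{equation}\label{eq:weight}
\|P\|\ge K^{-41g}\|X\|\ge K^{-55(g_0-g_{k+1})},
\end{equation}
so its core has at most $2g_0$ cells.

If $u\in L(y)$, let $F_u(y)$ be the union of those pieces of $X_u\cap C_u(y)$ on
whose cores $y$ is injective. Otherwise let $F_u(y)=\emptyset$. Put
\begin{align*}
Y_{u+1}&=\Bigl\{y\in Y^*:\ \sum_{i\le u}|F_i(y)|\le\delta|X|\Bigr\},\\
\load_u(x)&=\sum_{i\le u}\Pr_{y}\bigl[y\in Y_{i+1}\text{ and }x\in F_i(y)\bigr],\\
X_{u+1}&=\{x\in X:\ \load_u(x)\le10\delta\}.
\end{align*}
For every $y$, the sum of $|F_i(y)|$ over all $i$ with $y\in Y_{i+1}$ is at most
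$\delta|X|$. So the average of $\load_{v-1}$ over $X$ is at most $\delta$, and
$|X_v|\ge\frac9{10}|X|$.

Call $y$ \emph{saturated} if $y\notin Y_v$. We claim that at least half of $Y^*$
is saturated. Let $T'(u,B,x)$ be the core of the piece of $X_u\cap B$ containing
$x$, or the empty set if there is no such piece. Let $R(y)$ be the union of the
remainders of $X_u\cap C_u(y)$ over $u<v$, so that $|R(y)|\le\varepsilon|X|$. If
the event of Lemma~\ref{lem:cover} holds with a node $u$, and
$x\in X_v\setminus R(y)$, then $x\in F_u(y)$. Hence
\[
\Pr_{x,y}\Bigl[x\in\bigcup_uF_u(y)\Bigr]\ge\frac8{10}-2\varepsilon .
\]
The tables that are not saturated contribute at most $\delta$ to this probability.
The claim follows.

\textbf{Step 3: the move.}
For an item $\omega=(u,B)$ let $Y_\omega$ be the set of $y\in Y_{u+1}$ in which
$\omega$ occurs, and let $\mu^*(\omega)=|Y_\omega|/|Y^*|$. Call $\omega$
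\emph{light} if
\[
\mu^*(\omega)<K^{-2}\max\{\mu(\omega),2^{-K^2}\}.
\]
If $\omega$ is not light, then $\df Y_\omega\le2\Delta$, so $X\times Y_\omega$ is
good. Let $X^-_\omega$ and $Y^-_\omega$ be the sets that Lemma~\ref{lem:rare} gives
for this rectangle and our $g$. Let $E^+(y)$ be the union of $E(y)$, $R(y)$, and the
sets $X^-_\omega$ for all items $\omega$ that occur in $y$ and are not light. Since
$SK^{-42g}\le\varepsilon$, we have $|E^+(y)|\le3\varepsilon|X|$.

Let $y$ be saturated. The sum of $|F_u(y)|$ over all $u$ with $y\in Y_u$ exceeds
$\delta|X|$. Choose $u$ with $y\in Y_u$ and $|F_u(y)|>\delta|X|/S$. By averaging,
one of the pieces $P$ that make up $F_u(y)$ satisfies
\begin{equation}\label{eq:old}
\frac{|P\cap E^+(y)|}{|P|}\le\frac{3\varepsilon S}{\delta}\le3K^{-19g}.
\end{equation}
Put $J(y)=(u,C_u(y),P)$. For the other tables put $J(y)=\bot$. By
\eqref{eq:count}, the function $J$ has at most $2^{K^2}$ values, so
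\eqref{eq:info} applies. Let $\mu_j(\omega)$ be the probability that $\omega$ occurs
in $y$ given $J(y)=j$.

\textbf{Step 4: the new lists.}
Let $y$ be saturated, with $J(y)=j=(u,B,P)$. Take $i\in L(y)$ with $i<u$, and let
$\omega=(i,C_i(y))$. Since $y\in Y_u\subseteq Y_{i+1}$, we have $y\in Y_\omega$.
We put $i$ into the new list $L'(y)$ if
\begin{enumerate}
\item[(a)] $\mu_j(\omega)>8\mu(\omega)$, or
\item[(b)] $\omega$ is light, or
\item[(c)] $\omega$ is not light and $y\in Y^-_\omega$.
\end{enumerate}
Otherwise we say that $i$ is \emph{dropped}. If $y$ is not saturated, put
$L'(y)=\emptyset$.

We bound the expected number of nodes of each kind. For probability distributions
$\alpha$ and $\beta$, the divergence $\sum\alpha\ln(\alpha/\beta)$ is the sum of the
nonnegative terms $\alpha\ln(\alpha/\beta)-\alpha+\beta$. Where $\alpha>8\beta$,
such a term exceeds $\alpha$. Apply this to the joint distribution of
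$(\xi_{Y^*},J)$ and the product of its marginals. By \eqref{eq:info}, kind (a)
contributes at most $MK^{-2}$. Kind (b) contributes at most
$\sum_{\omega\text{ light}}\mu^*(\omega)\le(M+1)K^{-2}$. Kind (c) contributes at
most $K^{-2}\sum_\omega\mu^*(\omega)\le MK^{-2}$. By Markov's inequality,
\begin{equation}\label{eq:list}
\Pr_y\bigl[\,|L'(y)|\ge M/K\,\bigr]\le4/K .
\end{equation}

\textbf{Step 5: the dropped nodes cover little.}
For a saturated $y$ with $J(y)=(u,B,P)$ put
\[
G(y)=\bigl(P\setminus E^+(y)\bigr)\cap\bigcup_{i\text{ dropped}}F_i(y).
\]
Fix a value $j=(u,B,P)$ of $J$ and a pointer $x\in P$. Let $\Omega$ be the set of
all items $(i,C_i(y))$ such that $J(y)=j$, the node $i$ is dropped for $y$, and
$x\in F_i(y)\setminus E^+(y)$. Then
\[
\Pr_y[x\in G(y)\mid J(y)=j]\le\sum_{\omega\in\Omega}\mu_j(\omega).
\]

Take $\omega=(i,B')\in\Omega$ and a table $y$ that puts it there. Conditions (a)
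and (b) fail, so $\mu_j(\omega)\le8K^2\mu^*(\omega)$. Let $\rho$ be the core of the
piece of $X_i\cap B'$ containing $x$. The table $y$ is injective on $\rho$. Also
$y\in Y_\omega\setminus Y_\omega^-$ since (c) fails, and $x\notin X^-_\omega$ since
$x\notin E^+(y)$. By Lemma~\ref{lem:rare}, at least a $K^{-8g-4}$ fraction of the
tables $y'\in Y_\omega$ are injective on $\rho$. All of these have $x\in F_i(y')$.
Therefore
\[
\mu_j(\omega)\le8K^{8g+6}\Pr_{y'\in Y^*}\bigl[y'\in Y_\omega\text{ and }x\in F_i(y')\bigr].
\]

For a fixed $i$, the sets $Y_{(i,B')}$ are disjoint subsets of $Y_{i+1}$. All items
of $\Omega$ have $i<u$, and $x\in P\subseteq X_u$. So
\[
\sum_{\omega\in\Omega}\mu_j(\omega)\le8K^{8g+6}\load_{u-1}(x)\le80K^{8g+6}\delta=80K^{6-12g},
\]
where $\load_0=0$. Averaging over $x\in P$ and applying Markov's inequality for
each $j$, we get
\begin{equation}\label{eq:new}
\Pr_y\bigl[y\text{ is saturated and }|G(y)|>640K^{6-12g}|P|\bigr]\le1/8 .
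\end{equation}

\textbf{Step 6: the new state.}
At least a quarter of $Y^*$ is saturated and avoids the events in \eqref{eq:list}
and \eqref{eq:new}. Let $(u,B,P)$ be the most frequent value of $J$ on these
tables, and let $Y'$ be the set of those that have this value. The new state has
the node $u$, the rectangle $P\times Y'$, the lists $L'(y)$, the tests $T\cup T'$,
and the error sets
\[
E'(y)=(P\cap E^+(y))\cup G(y).
\]
For $y\in Y'$ we have $P\subseteq B=C_u(y)$, so the rectangle lies in $C_u$. The
tests have at most $2(k+1)g_0$ cells.

For (S1), the piece $P$ is spread and satisfies \eqref{eq:weight}. Every $y\in Y'$
is injective on its core, because $P$ is one of the pieces of $F_u(y)$. Also
$\df Y'\le\df Y^*+K^2+2\le1+2(k+1)K^6$.

For (S2), we have $|L'(y)|<M/K$. By \eqref{eq:old} and $g\ge4$,
\[
|E'(y)|/|P|\le3K^{-19g}+640K^{6-12g}\le K^{-10g}=\varepsilon_{k+1}.
\]

For (S3), let $y\in Y'$, $i\in[u-1]\setminus L'(y)$ and
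$x\in(P\cap C_i(y))\setminus E'(y)$. If $i\notin L(y)$, then $y$ is not injective
on $T(i,C_i(y),x)$ by the old condition (S3). Otherwise $i$ was dropped. We have
$x\in X_u\subseteq X_i$ and $x\notin R(y)$, so $x$ lies in a piece of
$X_i\cap C_i(y)$. But $x\notin F_i(y)$, since $x\notin G(y)$. Hence $y$ is not
injective on the core of that piece, which is $T'(i,C_i(y),x)$.
\end{proof}

\subsection{The lower bound for dags}
\begin{theorem}\label{th:dag}
Let $r\ge1$ and $q=2^{24r}\le K$. Every collision dag has size greater than $K^r$.
\end{theorem}
\begin{proof}
Suppose $S\le K^r$. Take $v=S$, the rectangle $X_{\rm all}\times Y_0$, the lists
$[S-1]$, and empty error sets and tests. This is a state of level $0$.
Lemma~\ref{lem:shrink} gives a state of level $r$. Its lists are empty by (S2),
which contradicts Lemma~\ref{lem:cover}.
\end{proof}

\section{\texorpdfstring{{\LSinf}}{LS of arbitrary degree} is not polynomially bounded}\label{sec:cnf}
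We first explain how a refutation becomes a collision dag. Let $x$ be a pointer and
$y$ a table for $q+1$ pigeons. Extend them to $K+1$ pigeons: a pigeon $j>q+1$ points
to $0^\ell$, and all its cells get the hole $j-1$.

We say that an assignment \emph{encodes} $(x,y)$ if two conditions hold. First,
$t_{e,h}=1$ exactly when the extended table sends $e$ to $h$. Second, every bit
$\beta$ of the extended pointer is represented by its group. For {\IPor} this means
that exactly one variable of the group is $1$, and it is of the form $z^\beta_b$.
For {\IPsum} it means that the group sums to $m+\beta$.

\begin{lemma}[from refutations to dags]\label{lem:reduce}
Let $r,D\ge1$ be integers with $rD\le a/200$, and let $q=2^{24r}$. A pointer
consists of $n=(q+1)\ell$ bits, and $n\le\sqrt K$.

Consider a semantic refutation of {\IPor} or {\IPsum}, and choose an encoding
assignment for every pair $(x,y)$. Suppose that for at least half of the tables $y$,
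every polynomial of the refutation becomes a polynomial of degree at most $D$ in
the bits of $x$. Then the refutation has more than $K^r$ lines.
\end{lemma}
\begin{proof}
We have $n\le200a\,2^{24r}$. The number $Q$ of multilinear monomials of degree at
most $D$ in $n$ variables is at most $(3n/D)^D$. Using $r,D\le rD\le a/200$, we get
\[
\log\bigl((n+1)Q\bigr)\le(24r+\log a+8)+24rD+D\log\frac{600a}{D}\le\frac a2 .
\]
So $(n+1)Q\le\sqrt K$. In particular $q\le n\le\sqrt K$.

Next we count the sets $A=\{x:f(x)<0\}$ with $\deg f\le D$, by Chow's argument
\cite{Cho61}. Such a set is determined by the sums over $A$ of the $Q$ monomials.
Indeed, if $A'$ has the same sums, then $|A|=|A'|$ and
$\sum_{A\setminus A'}f=\sum_{A'\setminus A}f$. The right side is nonnegative, and
the left side is negative unless $A\subseteq A'$. So there are at most
$(2^n+1)^Q\le2^{\sqrt K}$ such sets.

Let $Y_0$ be the set of tables from the statement. Let $C_u$ be the set of pairs
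$(x,y)$ with $y\in Y_0$ whose assignment falsifies the $u$-th line. A line combines
at most $\sqrt K$ inequalities, so $C_u$ has at most $2^K$ sections. A derived line
gives an inner node. The only input inequalities that can be falsified come from
collision clauses for two pigeons of $[q+1]$, and these give leaves. The other input
inequalities give empty sets. So we have a collision dag, and
Theorem~\ref{th:dag} applies.
\end{proof}

\begin{theorem}\label{th:cnf}
Let $r=\lfloor\sqrt{a/200}\rfloor$. Every semantic refutation of the formula
{\IPor} has more than $K^r$ lines or more than $K^r$ distinct monomials. In
particular, every {\LSinf} refutation of it has size $N^{\Omega(\sqrt{\log N})}$,
where $N$ is the size of the formula.
\end{theorem}
\begin{proof}
Suppose that there are at most $K^r$ distinct monomials. In the group of each
pointer variable $p$ choose $b_0,b_1\in[m]$ independently at random. Substitute
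$1-p$ for $z^0_{b_0}$, $p$ for $z^1_{b_1}$, and $0$ for the rest of the group.

A monomial with more than $r$ distinct $z$-variables remains nonzero with
probability at most $m^{-r-1}$. So some choice turns all such monomials into zero.
This choice gives an encoding of every pair $(x,y)$. For every fixed $y$, all the
polynomials have degree at most $r$ in the bits of $x$. Apply
Lemma~\ref{lem:reduce} with $D=r$.
\end{proof}

\section{Boolean extension variables of small depth do not help}\label{sec:ext}
No semantic lower bound for a formula in CNF can tolerate even one layer of gates.
With one gate per clause we can add up the indicators that the clauses are false,
and the statement that this sum is at most zero is identically false. So here it is
essential that {\IPsum} is not a formula in CNF.

We use H\aa stad's switching lemma. A \emph{$\theta$-random restriction} leaves
each variable free with probability $\theta$ and otherwise gives it a random
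Boolean value, independently.

\begin{theorem}[\cite{Has86}; see {\cite[Sect.~4.4]{OD14}}]\label{th:switch}
Let $f$ be a DNF or a CNF of width at most $W$. After a $\theta$-random
restriction, the probability that $f$ requires decision trees of depth at least
$W'$ is at most $(5\theta W)^{W'}$.
\end{theorem}

Our restrictions must keep the sum of every group in $\{m,m+1\}$. This is a rare
event, so we restrict in two stages.

\begin{lemma}[balanced restrictions]\label{lem:restrict}
Let $1\le r\le\sqrt{a/200}$ and $q=2^{24r}$. Let $\Gamma$ be a Boolean circuit in
the variables of {\IPsum}, of depth at most $\sqrt a$ and with at most $K^r$ gates.
Then encodings of the pairs $(x,y)$ can be chosen so that, for at least half of the
tables $y$, every gate of $\Gamma$ has degree at most $r$ in the bits of $x$.
\end{lemma}
\begin{proof}
Fix the groups of the pigeons $j>q+1$ so that they represent zeros. There remain
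$n=(q+1)\ell\le\sqrt K$ groups. We describe a random restriction that leaves one
\emph{live} variable in each of them and sets exactly $m$ of the other $2m$
variables to $1$. Giving the live variables the bits of $x$ then yields an
encoding. The distribution of the restriction does not depend on $y$. So it is
enough to fix $y$ and show that the restriction succeeds with probability at least
$1/2$.

\textbf{First stage.}
Let $W=3n\ell\le K$ and $s=\lfloor\sqrt a\rfloor$. Apply $s$ successive
$\frac1{10W}$-random restrictions. A gate whose inputs have decision trees of depth
$W$ is a DNF or a CNF of width $W$. Applying Theorem~\ref{th:switch} level by level,
we see that in the end all gates have decision trees of depth $W$, except with
probability $K^r2^{-W}$.

The composed restriction is $\theta$-random with $\theta=(10W)^{-s}$. Since
$\log(10W)\le24r+O(\log a)\le50\sqrt a$, we have $m^{-1/2}\le\theta\le1/2$. Call a
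group \emph{balanced} if it has an odd number, at least $\sqrt m$, of free
variables, and equally many zeros and ones among the others. The number of free
variables is binomial with mean at least $2\sqrt m$. So the first requirement holds
with probability $1/2-o(1)$. Given it, the second holds with probability at least
$1/(2m+1)$. Hence all groups are balanced with probability at least
$m^{-2n}=2^{-2n\ell}$.

We condition on this event. The probability that some gate has no decision tree of
depth $W$ becomes at most $K^r2^{-W}2^{2n\ell}=K^r2^{-n\ell}\le1/4$.

\textbf{Second stage.}
In each group choose the live variable at random among the free ones. Set a random
half of the other free variables to $1$ and the rest to $0$.

Fix a decision tree of depth $W$. Give the live variables random values as well,
and follow the resulting path. Given the whole assignment, the live variables of
different groups are independent. Each is uniform among the free variables of its
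group that have the majority value, and there are at least $\sqrt m/2$ of these.
So the path queries at least $r$ live variables with probability at most
$W^r(2/\sqrt m)^r$.

If the restricted tree has a path with $r$ live queries, then the random values
follow it through these queries with probability at least $2^{-r}$. Hence such a
path exists with probability at most $(4W/\sqrt m)^r\le(4K^{-49})^r$. By the union
bound over $K^r$ gates, with probability at least $3/4$ all the restricted trees
have depth less than $r$. Such a tree computes a polynomial of degree less than $r$.
\end{proof}

\begin{theorem}\label{th:ext}
Let $d$ be an integer with $1\le d\le a/200$, and let
$r=\lfloor\sqrt{a/(200d)}\rfloor$. Suppose that {\IPsum} has a semantic refutation
of degree $d$ over a Boolean circuit $\Gamma$ of depth at most $\sqrt a$. Then the
refutation has more than $K^r$ lines or $\Gamma$ has more than $K^r$ gates. Here
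$K^r=N^{\Omega(\sqrt{(\log N)/d})}$, where $N$ is the size of the system.
\end{theorem}
\begin{proof}
If $\Gamma$ has at most $K^r$ gates, take the encodings from
Lemma~\ref{lem:restrict}. For at least half of the tables, all polynomials of the
refutation have degree at most $D=dr$ in the bits of $x$. Since $rD\le a/200$,
Lemma~\ref{lem:reduce} applies.
\end{proof}

\begin{note}
The case $d=1$ includes polynomials of arbitrary degree in variables, their
negations and bounded-depth formulas, because a monomial in these is one more AND
gate.
\end{note}

We now restate the theorem for {\ExtLS}. Extension variables can evaluate a Boolean
circuit, using products for conjunctions and $1-v$ for negations.

\begin{definition}[Boolean depth and algebraic degree]
Suppose that some extension variables of an {\ExtLS} refutation compute the gates of
a Boolean circuit of depth $s$ and their negations, with at least one variable for
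each gate. Call these variables and the input variables \emph{Boolean}, and give
them degree $1$. Constants have degree $0$. Any other extension variable gets the
sum of the degrees of its arguments if it is a product, and their maximum otherwise.
The refutation has \emph{Boolean depth $s$} and \emph{algebraic degree $d$} if, in
each of its monomials, the degrees of the non-Boolean factors, counted with
multiplicity, add up to at most $d$.
\end{definition}

\begin{corollary}\label{cor:extls}
Every {\ExtLS} refutation of {\IPsum} of Boolean depth at most $\sqrt a-1$ and
algebraic degree $d\le a/200-1$ has size $N^{\Omega(\sqrt{(\log N)/(d+1)})}$. This
is superpolynomial whenever $d=o(\log N)$.
\end{corollary}
\begin{proof}
For every monomial add to the circuit one gate computing the product of its Boolean
factors. Replace the other extension variables by the polynomials they denote. The
lines that introduce extension variables become identically true, and every other
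step is sound and has at most two premises. We obtain a semantic refutation of
degree $d+1$ over a circuit of depth at most $\sqrt a$. The number of gates is at
most twice the size of the refutation. Apply Theorem~\ref{th:ext}.
\end{proof}

\section{Linear extension variables give short refutations}\label{sec:upper}
The proof below combines the {\LS} refutation of the pigeonhole principle
\cite{Pud99} with the derivation of integrality of linear forms from \cite{GHP02}.

\begin{theorem}\label{th:upper}
Both {\IPor} and {\IPsum} have {\ExtLS} refutations of size $N^{O(1)}$ and degree
$O(\log N)$ in which every extension variable denotes a linear polynomial in the
input variables.
\end{theorem}
\begin{proof}
We use two identities. The first is
\begin{equation}\label{eq:atmost}
1-\sum_{i\le j}f_i=\Bigl(1-\sum_{i<j}f_i\Bigr)(1-f_j)+\sum_{i<j}(-f_if_j).
\end{equation}
It derives $1-\sum_if_i\ge0$ from the inequalities $1-f_i\ge0$ and $-f_if_j\ge0$
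for $i<j$. For the second, take input variables $z_1,z_2,\dots$ and an integer $c$,
and put $I_{j,c}=(z_1+\dots+z_j-c)(z_1+\dots+z_j-c-1)$. Then $I_{0,c}=c(c+1)\ge0$
and
\begin{equation}\label{eq:int}
I_{j,c}=(1-z_j)I_{j-1,c}+z_jI_{j-1,c-1}+(z_j^2-z_j).
\end{equation}

\textbf{Recovering the pointer variables.}
For a group of {\IPsum} let $P=\sum_bz_b-m$. For a group of {\IPor} let
$P=\sum_bz^1_b$. In the second case, $-zz'=z(1-z-z')+(z^2-z)$ together with
\eqref{eq:atmost} gives $1-P-\sum_bz^0_b\ge0$. So in both cases we have $P\ge0$,
$1-P\ge0$, and the inequalities of {\IP} with $P$ in place of $p$. Identity
\eqref{eq:int} gives $P^2-P\ge0$.

Introduce a variable $p$ for $P$ by a chain of additions, and derive
$\pm(p-P)\ge0$. This gives $p\ge0$, $1-p\ge0$ and the inequalities of {\IP}. It
also gives
\[
p^2-p=(P^2-P)+(p-P)(p+P)+(P-p)\ge0 .
\]

\textbf{Refuting the indexed principle.}
For a cell $e=(j,\alpha)$, let $\chi_e$ be the product of $\ell$ literals that
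expresses $p_j=\alpha$. Then $\chi_e\ge0$ is derivable, and
$\sum_\alpha\chi_{(j,\alpha)}=1$ identically. For a clause with literals
$\lambda_i$ we have
\[
-\prod_i(1-\lambda_i)=\Bigl(\sum_i\lambda_i-1\Bigr)\prod_i(1-\lambda_i)
+\sum_i(\lambda_i^2-\lambda_i)\prod_{i'\ne i}(1-\lambda_{i'}).
\]
So every collision clause yields $-\chi_e\chi_{e'}t_{e,h}t_{e',h}\ge0$.

Put $f_{j,h}=\sum_\alpha\chi_{(j,\alpha)}t_{(j,\alpha),h}$. Summing over cells, we
derive $-f_{j,h}f_{j',h}\ge0$ for $j\ne j'$. Multiplying $1-t_{e,h}\ge0$ and
$\sum_ht_{e,h}-1\ge0$ by $\chi_e$ and summing, we derive $1-f_{j,h}\ge0$ and
$\sum_hf_{j,h}-1\ge0$. By \eqref{eq:atmost} we get $1-\sum_jf_{j,h}\ge0$. Adding
the last two families over all $j$ and all $h$ gives $-1\ge0$.

Each monomial in this part involves the pointer variables of at most two pigeons
and at most two table variables, all with exponents at most two. There are
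$N^{O(1)}$ such monomials, and their degree is $O(\ell)$. The coefficients have
$O(\log N)$ bits.
\end{proof}

Substituting the linear polynomials for the extension variables, and using
Theorem~\ref{th:cnf}, we get the following.

\begin{corollary}
The smallest {\LSinf} refutation of {\IPor} has size between
$N^{\Omega(\sqrt{\log N})}$ and $N^{O(\log N)}$. The system {\LSinf} does not
polynomially simulate {\ExtLS} on formulas in CNF, even if the extension rule is
restricted to linear polynomials.
\end{corollary}

\section{Further research}\label{sec:oq}
Is {\LSinf} polynomially bounded on formulas in $3$-CNF? Such formulas have short
semantic refutations of degree three, so a lower bound would have to use the
syntax of the rules. The same is true for formulas of any width once there are
variables for negations.

Lemma~\ref{lem:shrink} loses a constant factor in the exponent of the error, and so
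Theorem~\ref{th:dag} gives only $m^{\Omega(\log q)}$. Can this be improved to
$m^{q^{\Omega(1)}}$? That would give exponential lower bounds for every constant
degree and would narrow the gap in the last corollary.

Finally, the next subsystem of {\ExtLS} to attack is the one from
Theorem~\ref{th:upper}, with linear extension variables and unrestricted degree.
Is some system of linear inequalities in Boolean variables hard for it?

\small
\begin{thebibliography}{GLMWZ16}

\bibitem[AGHT20]{AGHT20}
Y.~Alekseev, D.~Grigoriev, E.~A. Hirsch, and I.~Tzameret.
Semi-algebraic proofs, IPS lower bounds and the $\tau$-conjecture: Can a natural
number be negative? In \emph{STOC 2020}, pages 54--67.

\bibitem[AH22]{AH22}
Y.~Alekseev and E.~A. Hirsch.
The power of the Binary Value Principle. arXiv preprint, October 2022.

\bibitem[Ale21]{Ale21}
Y.~Alekseev.
A lower bound for Polynomial Calculus with extension rule.
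In \emph{CCC 2021}, pages 21:1--21:18.

\bibitem[BPS07]{BPS07}
P.~Beame, T.~Pitassi, and N.~Segerlind.
Lower bounds for Lov\'asz--Schrijver systems and beyond follow from multiparty
communication complexity. \emph{SIAM J. Comput.}, 37(3), 2007.

\bibitem[BRS11]{BRS11}
B.~Barak, P.~Raghavendra, and D.~Steurer.
Rounding semidefinite programming hierarchies via global correlation.
In \emph{FOCS 2011}.

\bibitem[Cho61]{Cho61}
C.~K. Chow.
On the characterization of threshold functions.
In \emph{Symposium on Switching Circuit Theory and Logical Design}, 1961.

\bibitem[dREGR26]{dREGR26}
S.~F. de~Rezende, D.~Engstr\"om, Y.~Ghannane, and K.~Risse.
Superpolynomial length lower bounds for tree-like semantic proof systems with
bounded line size. arXiv:2604.28172, 2026.

\bibitem[ER60]{ER60}
P.~Erd\H os and R.~Rado.
Intersection theorems for systems of sets. \emph{J. London Math. Soc.}, 35, 1960.

\bibitem[GGKS20]{GGKS20}
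A.~Garg, M.~G\"o\"os, P.~Kamath, and D.~Sokolov.
Monotone circuit lower bounds from resolution. \emph{Theory Comput.}, 16, 2020.

\bibitem[GHP02]{GHP02}
D.~Grigoriev, E.~A. Hirsch, and D.~V. Pasechnik.
Complexity of semialgebraic proofs. \emph{Mosc. Math. J.}, 2(4):647--679, 2002.

\bibitem[GLMWZ16]{GLMWZ16}
M.~G\"o\"os, S.~Lovett, R.~Meka, T.~Watson, and D.~Zuckerman.
Rectangles are nonnegative juntas. \emph{SIAM J. Comput.}, 45(5), 2016.

\bibitem[GP18]{GP18}
M.~G\"o\"os and T.~Pitassi.
Communication lower bounds via critical block sensitivity.
\emph{SIAM J. Comput.}, 47(5), 2018.

\bibitem[GPW20]{GPW20}
M.~G\"o\"os, T.~Pitassi, and T.~Watson.
Query-to-communication lifting for BPP. \emph{SIAM J. Comput.}, 49(4), 2020.

\bibitem[H{\aa}s86]{Has86}
J.~H{\aa}stad.
Almost optimal lower bounds for small depth circuits. In \emph{STOC 1986}.

\bibitem[O'D14]{OD14}
R.~O'Donnell.
\emph{Analysis of Boolean Functions}. Cambridge Univ. Press, 2014.

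\bibitem[Pud99]{Pud99}
P.~Pudl\'ak.
On the complexity of the propositional calculus.
In \emph{Sets and Proofs}, pages 197--218. Cambridge Univ. Press, 1999.

\bibitem[Raz95]{Raz95}
A.~A. Razborov.
Unprovability of lower bounds on circuit size in certain fragments of bounded
arithmetic. \emph{Izv. Math.}, 59(1), 1995.

\bibitem[RM99]{RM99}
R.~Raz and P.~McKenzie.
Separation of the monotone NC hierarchy. \emph{Combinatorica}, 19(3), 1999.

\bibitem[RT12]{RT12}
P.~Raghavendra and N.~Tan.
Approximating CSPs with global cardinality constraints using SDP hierarchies.
In \emph{SODA 2012}.

\bibitem[RW93]{RW93}
A.~A. Razborov and A.~Wigderson.
$n^{\Omega(\log n)}$ lower bounds on the size of depth-3 threshold circuits with
AND gates at the bottom. \emph{Inform. Process. Lett.}, 45(6), 1993.

\bibitem[She26]{She26}
K.~Sheshadri.
Exponential lower bounds for DAG-like Lov\'asz--Schrijver proofs with squares.
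Preprint, 2026.

\bibitem[Sok17]{Sok17}
D.~Sokolov.
Dag-like communication and its applications. In \emph{CSR 2017}.

\bibitem[Vio07]{Vio07}
E.~Viola.
Pseudorandom bits for constant-depth circuits with few arbitrary symmetric gates.
\emph{SIAM J. Comput.}, 36(5), 2007.

\end{thebibliography}
\end{document}
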